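\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\newenvironment{cproof}{\par\noindent\emph{Proof.} }{\hfill$\boxtimes$\par\medskip}

\newcommand\res{\mathbin\upharpoonright}
\newcommand\s{\subseteq}
\newcommand\sq{\sqsubseteq}
\newcommand\pid{\textsf{\textup{PID}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\ch{\textsf{\textup{CH}}}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\bP{\mathbb P}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\bT{\mathbb T}
\newcommand\bS{\mathbb S}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\new}{new}
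\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\pad}{pad}

\subjclass[2020]{Primary 03E35; Secondary 03E05, 03E50, 03E55}

\begin{document}
\title{The higher P-ideal dichotomy and the GCH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, from a huge cardinal, that the generalized continuum hypothesis is
consistent with the full P-ideal dichotomy for sets of size $\aleph_1$ modulo
countable sets. The construction works with any regular uncountable cardinal
below the large cardinals in place of $\aleph_1$. It lifts the theorem of
Abraham and Todorcevic, and of Todorcevic, that the P-ideal dichotomy can be
forced without adding reals. In the resulting model of $\gch$ there are no
$\aleph_2$-Souslin trees, and no regular cardinal above $\aleph_2$ carries an
unbounded subadditive coloring with $\aleph_1$ colors. The main tool is a
method for iterating without adding subsets of $\aleph_1$.
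\end{abstract}

\maketitle

\section{Introduction}

Let $\mu<\nu$ be infinite regular cardinals. A coloring $c:[\nu]^2\to\mu$ is
\emph{subadditive} if $c(\alpha,\gamma)\le\max\{c(\alpha,\beta),c(\beta,\gamma)\}$
and $c(\alpha,\beta)\le\max\{c(\alpha,\gamma),c(\beta,\gamma)\}$ for all
$\alpha<\beta<\gamma<\nu$. It is \emph{unbounded} if $c``[A]^2$ is cofinal in
$\mu$ for every $A\in[\nu]^\nu$. The study of these colorings by Lambie-Hanson
and Rinot \cite{kf3} brings out an asymmetry. By arguments of Todorcevic and
Viale, the P-ideal dichotomy rules them out for $\mu=\omega$ and all
$\nu\ge\aleph_2$, whereas for uncountable $\mu$ even Martin's Maximum does not
\cite[\S3.4]{kf3}. The argument for $\mu=\omega$ makes sense at every regular
cardinal. What it lacks there is the dichotomy.

\begin{defn}
Let $\mu$ be an infinite regular cardinal. Call a set \emph{small} if it has
size less than $\mu$, and write $a\s^*b$ if $a\setminus b$ is small.
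A \emph{$P_\mu$-ideal} on a set $X$ is an ideal $I$ with
$[X]^{<\mu}\s I\s[X]^{\le\mu}$ in which any $\mu$ members have a
$\s^*$-upper bound. A set $Z\s X$ is \emph{orthogonal} to $I$ if $Z\cap a$ is
small for all $a\in I$. The principle $\pid_\mu$ asserts that for every set $X$
and every $P_\mu$-ideal $I$ on $X$, one of the following holds:
\begin{enumerate}
\item there is $Y\in[X]^{\mu^+}$ with $[Y]^{\mu}\s I$;
\item $X$ is the union of $\mu$ sets orthogonal to $I$.
\end{enumerate}
\end{defn}

Thus $\pid_\omega$ is the usual P-ideal dichotomy. Its best-known feature is
that it is compatible with $\gch$. This was proved by Abraham and Todorcevic
\cite{at} for $X=\omega_1$, and by Todorcevic \cite{tod} in general, and it
subsumes Jensen's theorem that $\ch$ is consistent with Souslin's Hypothesis
\cite{dj}.

One cardinal higher, the theory of iterations adding no reals has no direct
counterpart. Indeed, Shelah showed that the uniformization principles which a
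straightforward generalization would yield are false under $\ch$
\cite[Appendix, \S3]{pif}. Laver and Shelah \cite{ls} obtained $\ch$ with no
$\aleph_2$-Souslin trees, but their forcing makes $2^{\aleph_1}>\aleph_2$.
Our main result is that the whole dichotomy can nevertheless be lifted, together
with its cardinal arithmetic.

\begin{thma}
Suppose that $\mu<\kappa<\lambda$, where $\mu$ is regular and uncountable,
$\kappa$ is almost huge with target $\lambda$, and $\lambda$ is supercompact.
Then there is a $({<}\mu)$-closed forcing extension in which:
\begin{enumerate}
\item $\mu^{<\mu}=\mu$, $\kappa=\mu^+=2^\mu$ and $\lambda=\kappa^+=2^\kappa$;
\item $\pid_\mu$ holds.
\end{enumerate}
If $\gch$ holds in the ground model, then it holds in the extension.
\end{thma}

\begin{thmb}
If $\zfc$ is consistent with a huge cardinal, then it is consistent with
$\gch+\pid_{\omega_1}$. In any model of $\pid_{\omega_1}$:
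\begin{enumerate}
\item no regular $\nu>\aleph_2$ carries an unbounded subadditive coloring into
$\omega_1$;
\item there are no $\aleph_2$-Souslin trees.
\end{enumerate}
\end{thmb}

The bound on $\nu$ in Clause~(1) is sharp, as shown by Todorcevic's function
$\rho:[\omega_2]^2\to\omega_1$ (see \cite[\S3.2]{kf3}). The compatibility of
Clause~(2) with $\gch$ is a long-standing problem; a solution by other methods
was announced in the preprint \cite{ag}. By Rinot \cite{rinot}, this consequence
alone requires a weakly compact cardinal.

To prove Theorem~A we collapse $\kappa$ to $\mu^+$ and then iterate
$({<}\mu)$-closed trees with supports of size $\mu$. The difficulty is to show
that no $\mu$-sequences are added. Given the almost huge embedding $j$, we read
a generic filter $g$ for the iteration off the collapse between $\kappa$ and
$\lambda$, one coordinate at a time, and find a lower bound for $j``g$. For the
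lower bound to exist, the reading at each coordinate has to obey restrictions
that depend on earlier parts of the collapse. The heart of the proof is that
infinitely many such restrictions can be obeyed together without destroying
genericity.

Several ingredients have precedents. Building promises into the conditions goes
back to Jensen \cite{dj} and is central in \cite{at,tod}. Anticipating the
generic future by a tower of models is Shelah's method for adding no reals
\cite[Ch.~V]{pif}. Diamond sequences and trees of conditions were used in
iterations with uncountable supports by Ros{\l}anowski and Shelah
\cite{rs1,rs2} and by Eisworth \cite{eis}. The use of a collapsed large cardinal
at $\mu^+$ is from \cite{ls}, and our collapse is in the spirit of Kunen's
\cite{kunen}. The final reflection argument is that of Baumgartner's
consistency proof for the proper forcing axiom.

\subsection{Organization of this paper}
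Section~\ref{prelim} introduces the collapse. In Section~\ref{iter} we define
the iterations, isolate a strong form of distributivity, and prove a fusion
lemma for it. In Section~\ref{read} we construct a particular iteration and
show that generic filters for it can be read from the collapse. Theorem~A is
proved in Section~\ref{model} and Theorem~B in Section~\ref{apps}.

\subsection{Notation and conventions}
From now on, $\mu$ is regular and uncountable. We write $\sq$ for the initial
segment relation, and $q\le p$ when $q$ is the stronger condition. An elementary
submodel is \emph{suitable} if it has size $\mu$, includes $\mu+1$, and is closed
under small sequences. A suitable model includes each of its elements of size
at most $\mu$. The cardinal $\kappa$ is \emph{almost huge with target $\lambda$}
if there is an elementary $j:V\to M$ with critical point $\kappa$ such that
$j(\kappa)=\lambda$ and ${}^{<\lambda}M\s M$.

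\section{Preliminaries}\label{prelim}

A $P_\mu$-ideal on $X$ is \emph{nontrivial} if $X$ is not the union of $\mu$
orthogonal sets. A set $B$ is a \emph{cover} of a family $J$ if $a\s^*B$ for all
$a\in J$. Note that a $P_\mu$-ideal is closed under small unions.

\begin{lemma}\label{interp}
If $|J|\le\mu$ and $\mathcal B$ is a family of at most $\mu$ covers of $J$, then
$J$ has a cover $B\s\bigcup J$ such that $B\s^*B'$ for all $B'\in\mathcal B$.
\end{lemma}
\begin{proof}
Write $J=\{a_i\mid i<\mu\}$ and $\mathcal B=\{B_i\mid i<\mu\}$, and take
$B:=\bigcup_{i<\mu}(a_i\cap\bigcap_{k\le i}B_k)$.
\end{proof}

\begin{defn}
For an ordinal $\gamma$, a condition in $\bC_\gamma$ is a function $c$ whose
domain is a set of pairs $(\nu,\alpha)$ with $\nu$ regular and
$\mu\le\nu\le\alpha<\gamma$. We call $\nu$ the \emph{row} and $\alpha$ the
\emph{column}. Each \emph{list} $c(\nu,\alpha)$ is a nonempty small sequence of
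elements of $2\times V_\alpha$. The \emph{type} of an entry is its first
coordinate. We require that:
\begin{enumerate}
\item fewer than $\mu$ rows occur, and row $\nu$ has fewer than $\nu$ lists;
\item in all the lists together, there are fewer than $\mu$ entries of type $1$.
\end{enumerate}
Missing lists are regarded as empty. A condition is strengthened by
end-extending its lists. We write $c\res\beta$ for the restriction of $c$ to the
columns below $\beta$.
\end{defn}

Small descending sequences in $\bC_\gamma$ have infima, and $\bC_\gamma$ is the
product of its parts below and from any given column. A generic filter yields,
at each $(\nu,\alpha)$, a list of length $\mu$ that enumerates
$2\times V_\alpha$. For $\mu\le\delta<\gamma$ and $i<\mu$, let $D^\delta_i:=A$ if
the $i^{th}$ entry of the generic list at $(\mu,\delta)$ is $(0,A)$ with
$A\s i\times i$, and let $D^\delta_i:=\emptyset$ otherwise. Put
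$S_\delta:=\{i<\mu\mid D^\delta_i\ne\emptyset\}$.

\begin{lemma}\label{collapse}
Suppose that $\gamma>\mu$ is a Mahlo cardinal.
\begin{enumerate}
\item $\bC_\gamma\s V_\gamma$ is $\gamma$-cc, and it forces $\mu^{<\mu}=\mu$ and
$\gamma=\mu^+=2^\mu$.
\item In any extension by $\bC_\gamma$ followed by a $({<}\mu)$-closed forcing,
for all $A\s\mu\times\mu$ and $\delta\in[\mu,\gamma)$, the set
$\{i<\mu\mid D^\delta_i=A\cap(i\times i)\}$ is stationary.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\beta\in(\mu,\gamma]$ is inaccessible, then $c\res\beta\in V_\beta$ for
every condition $c$. The chain condition follows by Fodor's lemma, and the rest
by counting names.

(2) Given names for $A$ and for a club, build a descending $\omega$-sequence of
conditions and an increasing sequence $\langle i_n\mid n<\omega\rangle$ in $\mu$.
Arrange that condition $n+1$ forces $i_n$ into the club and decides
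$A\cap(i_n\times i_n)$, and that its list at $(\mu,\delta)$ has length between
$i_n$ and $i_{n+1}$. There is a lower bound in which this list has length exactly
$i:=\sup_ni_n$. Append the decided value of $(0,A\cap(i\times i))$.
\end{proof}

\section{Steerable iterations}\label{iter}

In this section we assume only $\zfc$ and $\mu^{<\mu}=\mu$.

\subsection{Ideal iterations}

\begin{defn}\label{defiter}
An \emph{ideal iteration} of length $\xi$ is an iteration
$\langle\bP_\eta,\dot\bQ_\eta\mid\eta<\xi\rangle$ with supports of size at most
$\mu$, and with limit $\bP_\xi$, such that for every $\eta<\xi$ the poset
$\bP_\eta$ adds no $\mu$-sequences of ordinals and $\dot\bQ_\eta$ is obtained as
below from the following data:
\begin{itemize}
\item an ordinal $X_\eta$ and a name $\dot I_\eta$ for a nontrivial
$P_\mu$-ideal on $X_\eta$;
\item a name $\dot b_\eta$ for a function that assigns to each
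$J\in[I_\eta]^{\le\mu}$ a cover of $J$ belonging to $I_\eta$;
\item a set $R_\eta$ and a name $\dot\varphi_\eta$ for a function from
$[R_\eta]^{\le\mu}\times\mu$ to $[X_\eta]^{<\mu}$;
\item an inaccessible $\chi_\eta$ and a finite tuple $z_\eta\in V_{\chi_\eta}$
whose entries include $\bP_\eta$ and the objects above.
\end{itemize}
An \emph{$\eta$-chain} is a ground model sequence
$t=\langle(N_\gamma,y_\gamma)\mid\gamma<\ell\rangle$, with $\ell<\mu^+$, such that
each $N_\gamma\prec V_{\chi_\eta}$ is suitable,
$z_\eta,t\res\gamma\in N_\gamma$, and $y_\gamma\in X_\eta$. The $y_\gamma$ are
its \emph{points}. Given a $\bP_\eta$-generic filter $\Gamma_\eta$, put
\[
N(t):=\bigcup_{\gamma<\ell}N_\gamma[\Gamma_\eta]
\quad\text{and}\quad \hgt(t):=N(t)\cap\mu^+.
\]
Then $\bQ_\eta$, ordered by end-extension, consists of the $\eta$-chains $t$ for
which:
\begin{enumerate}
\item[(Q1)] for all $\gamma<\ell$, no set in $N_\gamma[\Gamma_\eta]$ that is
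orthogonal to $I_\eta$ contains $y_\gamma$;
\item[(Q2)] for every $\bar\ell\le\ell$ of cofinality $\mu$, there is a continuous
nondecreasing sequence $\langle\ell_i\mid i<\mu\rangle$ of ordinals below
$\bar\ell$, cofinal in $\bar\ell$, such that, with $N:=N(t\res\bar\ell)$, for all
sufficiently large $i<\mu$,
\[
\{y_\gamma\mid\ell_i\le\gamma<\bar\ell\}\s
b_\eta(N\cap I_\eta)\setminus\varphi_\eta(N\cap R_\eta,i).
\]
\end{enumerate}
\end{defn}

Singletons are orthogonal, so the points of a condition are distinct. By
induction on length, the set of points of a condition belongs to $I_\eta$. For
$t\sq t'$, let $\new(t',t)$ be the set of points of $t'$ that come after $t$.

The tree $\bQ_\eta$ is closed under initial segments and small increasing unions.
As $I_\eta$ is nontrivial, for every $t\in\bQ_\eta$ and every suitable ground
model $N\prec V_{\chi_\eta}$ containing $z_\eta$ and $t$, there is $y$ with
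$t{}^\frown\langle(N,y)\rangle\in\bQ_\eta$. Hence the models of a generic branch
exhaust $V_{\chi_\eta}$. If $\Gamma\s\bP_\xi$ is generic, we write $\Gamma_\eta$
for its restriction to $\bP_\eta$, and $T_\eta$ for the union of the generic
filter on $\bQ_\eta$.

Up to forced equality, a name for a member of $\bQ_\eta$ is determined by the map
sending each condition that decides it to the decided value. We use one canonical
name for each such map. These names belong to $V_{\chi_\eta}$. Off the support of
$p$, we let $p(\eta)$ name the empty chain. Small descending sequences in
$\bP_\xi$ have infima, computed coordinatewise as names for unions.

\begin{lemma}\label{basic}
\begin{enumerate}
\item For $p,q\in\bP_\xi$, either $q\le p$, or there are $r\le q$ and $\eta<\xi$
such that $r\res\eta$ forces $r(\eta)$ and $p(\eta)$ to be incomparable. In
particular, for generic $\Gamma$, we have $p\in\Gamma$ iff
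$p(\eta)^{\Gamma_\eta}\sq T_\eta$ for all $\eta<\xi$.
\item For small $u\s\xi$, there are densely many $r\in\bP_\xi$ such that
$r\res\eta$ decides $r(\eta)$ for all $\eta\in u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clause~(1) holds because every node of $\bQ_\eta$ has more than one immediate
successor. For Clause~(2), take the infimum of a descending sequence
$\langle r_n\mid n<\omega\rangle$ in which $r_{n+1}$ decides $r_n(\eta)$ for all
$\eta\in u$.
\end{proof}

\subsection{Schemes and towers}

A \emph{menu} is a function $F$ on a small subset of $\xi$ with
$F(\eta)\in[X_\eta]^{<\mu}$ for all $\eta\in\dom(F)$.

\begin{defn}
A \emph{scheme} on $\mathcal A\s\bP_\xi$ is a map $\sigma$ that assigns a
condition $\sigma(p,F)\le p$ to each $p\in\mathcal A$ and each menu $F$, such
that:
\begin{enumerate}
\item[(S1)] for each $p$, the map $\sigma(p,\cdot)$ takes at most $\mu$ values;
\item[(S2)] $\sigma(p,F)\res\eta$ depends only on $p\res\eta$ and $F\res\eta$;
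\item[(S3)] there are $\bP_\eta$-names $\dot a_\eta$ for members of $\dot I_\eta$,
for $\eta<\xi$, such that whenever $q=\sigma(p,F)$ and $\eta\in\dom(F)$,
\[q\res\eta\Vdash\new(q(\eta),p(\eta))\s\dot a_\eta\setminus F(\eta).\]
\end{enumerate}
We say that $\bP_\xi$ is \emph{steerable} if for every
$\mathcal A\in[\bP_\xi]^{\le\mu}$ and every family of at most $\mu$ dense open
sets, there is a scheme on $\mathcal A$ whose values lie in all of these sets.
\end{defn}

A steerable iteration adds no $\mu$-sequences of ordinals. A scheme for
$\bP_\zeta$, $\zeta\le\xi$, will also be applied to conditions in $\bP_\xi$, by
leaving the coordinates from $\zeta$ on unchanged.

\begin{defn}
Fix a large regular $\Theta$. A \emph{tower} is a sequence
$\langle(\zeta_\alpha,L_\alpha,K_\alpha)\mid\alpha<\theta\rangle$, with
$\theta<\mu^+$, such that the ordinals $\zeta_\alpha\le\xi$ are nondecreasing and,
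for all $\alpha<\theta$:
\begin{itemize}
\item $\bP_{\zeta_\alpha}$ is steerable;
\item $L_\alpha\in K_\alpha$ are suitable elementary submodels of $H_\Theta$;
\item $L_\alpha$ contains the restriction of the sequence to $\alpha$, and the
iteration up to $\zeta_\alpha$ with its data.
\end{itemize}
Let $E_\alpha$ be the set of those $r\in\bP_{\zeta_\alpha}\cap K_\alpha$ that lie
in every dense open subset of $\bP_{\zeta_\alpha}$ belonging to $L_\alpha$.
\end{defn}

\begin{lemma}\label{tower}
Given a tower as above, there is a scheme on
\[\{p\in\bP_\xi\mid p\res\zeta_\alpha\in L_\alpha\text{ for all }\alpha<\theta\}\]
each of whose values forces that $\dot\Gamma_{\zeta_\alpha}$ meets $E_\alpha$ for
all $\alpha<\theta$.
\end{lemma}
\begin{proof}
We use induction on $\theta$. The case $\theta=0$ is trivial. If $\theta=1$,
apply steerability inside $K_0$ to $\bP_{\zeta_0}\cap L_0$ and the dense open sets
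in $L_0$. By (S1), the values of the resulting scheme lie in $K_0$.

Suppose that $\theta>1$. Divide $\theta$ into consecutive intervals
$[\theta_i,\theta_{i+1})$, $i<\nu$, with $\langle\theta_i\mid i\le\nu\rangle$
increasing and continuous. Here $\nu=2$ and $\theta_1=\theta-1$ if $\theta$ is a
successor, and $\nu=\cf(\theta)$ otherwise. Apply the induction hypothesis to the
$i^{th}$ interval and the iteration up to
$\sup_{\alpha<\theta_{i+1}}\zeta_\alpha$, obtaining a scheme $\sigma_i$ with names
$\dot a^i_\eta$. If $\theta_{i+1}<\theta$, choose the scheme and its sequence of
names in $L_{\theta_{i+1}}$.

For $p$ as in the statement and menus $F_0,F_1,\ldots$, the \emph{run} on these
menus is given by $p_0:=p$ and $p_{i+1}:=\sigma_i(p_i,F_i)$, with infima at limit
stages below $\mu$. By (S1) and the closure of the models,
\begin{equation}\label{inL}
p_i\res\zeta_\alpha\in L_\alpha\quad\text{whenever }\theta_i\le\alpha<\theta,
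\end{equation}
so the run is well-defined. If $\nu<\mu$, let $\sigma(p,F)$ be the last term of
the run with $F_i=F$ for all $i$. This works, with $\dot a_\eta$ a name for
$\bigcup_{i<\nu}\dot a^i_\eta$.

Assume now that $\nu=\mu$. Put $K:=\bigcup_{\alpha<\theta}K_\alpha$ and
$u:=K\cap\sup_{\alpha<\theta}\zeta_\alpha$, and write $u$ as an increasing union
of small sets $u_i$, $i<\mu$. By \eqref{inL}, no run changes a coordinate
outside $u$.

Fix $p$ and $F$. We define names for menus $F_i$ with domain
$u_i\cup(u\cap\dom(F))$. For $\eta\in u$, in the extension by $\Gamma_\eta$, let
$N^\eta:=K[\Gamma_\eta]\cap V_{\chi_\eta}[\Gamma_\eta]$ and
$a_\eta:=b_\eta(N^\eta\cap I_\eta)$. For $\eta\in\dom(F_i)$, let
\[
F_i(\eta):=(a^i_\eta\setminus a_\eta)\cup
\bigcup_{k\le i}\varphi_\eta(N^\eta\cap R_\eta,k)\cup(F(\eta)\cap K),
\]
omitting the last term if $\eta\notin\dom(F)$. This set is small, because
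$a^i_\eta\in N^\eta\cap I_\eta$. Every proper initial segment of
$\langle F_i\mid i<\mu\rangle$ lies in the ground model, so the run
$\langle p_i\mid i<\mu\rangle$ on these menus makes sense in the extension. By
(S2), both $p_i\res(\eta+1)$ and $t_i:=p_i(\eta)^{\Gamma_\eta}$ can be computed
from $\Gamma_\eta$. Let $q(\eta)$ name $\bigcup_{i<\mu}t_i$ if this is a condition
extending $p(\eta)$, and name $p(\eta)$ otherwise. For $\eta\notin u$, let
$q(\eta):=p(\eta)$. Set $\sigma(p,F):=q$. Then $q\le p$, and (S1) and (S2) hold.

\begin{claim}
If $\Gamma$ is generic and $q\in\Gamma$, then $p_i\in\Gamma$ for all $i<\mu$.
\end{claim}
\begin{cproof}
We show by induction on $\eta$ that $p_i\res\eta\in\Gamma_\eta$ for all $i$. By
Lemma~\ref{basic}(1), it suffices to assume this for some $\eta\in u$ and to prove
that $t:=\bigcup_{i<\mu}t_i$ belongs to $\bQ_\eta$. The $t_i$ form a continuous
increasing sequence of conditions, so $t$ is an $\eta$-chain. By \eqref{inL}, each
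$t_i$ belongs to $K[\Gamma_\eta]$, and hence $N(t)\s N^\eta$.

Conversely, let $x\in K\cap V_{\chi_\eta}$. Fix $\alpha$ with $x,\eta\in L_\alpha$
and $\eta<\zeta_\alpha$, and $i$ with $\alpha<\theta_i$. Extend $\Gamma_\eta$ to a
generic filter that contains $p_i$ and whose $\eta^{th}$ branch continues $t_i$
with a model not in $K[\Gamma_\eta]$. This filter contains some $r\in E_\alpha$.
Since $r(\eta)^{\Gamma_\eta}\in K[\Gamma_\eta]$, we have
$r(\eta)^{\Gamma_\eta}\sq t_i$. By the definition of $E_\alpha$, some model of
$r(\eta)^{\Gamma_\eta}$ contains $x$. Thus $N(t)=N^\eta$.

In particular, $t\ne t_i$ for all $i$, so the length of $t$ has cofinality $\mu$.
If $\eta\in u_i$, then (S3) for the schemes $\sigma_k$, $k\ge i$, gives
$\new(t,t_i)\s a_\eta\setminus\varphi_\eta(N^\eta\cap R_\eta,i)$. So the lengths of
the $t_i$ witness (Q2).
\end{cproof}

It follows that $q$ forces the generic filter to meet every $E_\alpha$.
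Consequently, for $\eta\in u$, $q\res\eta$ forces that $K[\Gamma_\eta]$ and $K$ have
the same ordinals. If $\eta\in u\cap\dom(F)$, then $\eta\in\dom(F_i)$ for all $i$,
so $q\res\eta$ forces that $\new(q(\eta),p(\eta))$ is a subset of $a_\eta\cap K$
disjoint from $F(\eta)\cap K$. This gives (S3).
\end{proof}

\section{Reading generic filters from the collapse}\label{read}

Let $\mu<\kappa<\lambda$ be as in Theorem~A, and let $j:V\to M$ be an almost huge
embedding with $j(\kappa)=\lambda$. Write $\bC_\lambda=\bC_\kappa\times\bT$, and
let $\bT_\gamma:=\{c\res\gamma\mid c\in\bT\}$. Fix a $\bC_\kappa$-generic $G$ and
put $W:=V[G]$. Whenever $H$ is $\bT$-generic over $W$, the embedding lifts to
\[j:W\to M^*:=M[G\times H].\]
By the $\lambda$-cc, $M^*$ is closed under $\mu$-sequences in $W[H]$. In $M^*$ we
have $\lambda=\mu^+$. All forcing statements about $\bT$ are made over $W$.

In $W$, the cardinal $\lambda$ is still supercompact. Fix there a Laver function
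$l:\lambda\to V^W_\lambda$ \cite{laver} and a well-ordering $\lhd$ of $\bT$. We
shall construct in $W$ an ideal iteration of length $\lambda$. Besides the data of
Definition~\ref{defiter}, each $\eta<\lambda$ will carry:
\begin{itemize}
\item ordinals $\kappa<\alpha_\eta<\rho_\eta<\chi_\eta<\lambda$ with
$\alpha_\eta>\sup_{\zeta<\eta}\chi_\zeta$;
\item a $\bT_{\alpha_\eta}$-name for a function $\Psi_\eta$ that assigns to each
$J\s([X_\eta]^{\le\mu})^W$ in $W[H\res\alpha_\eta]$ a cover $\Psi_\eta(J)\s X_\eta$
of $J$;
\item a $\bT_{\rho_\eta}$-name for a function $f_\eta:\mu\to[X_\eta]^{<\mu}$.
\end{itemize}
We first explain how these objects are used, and then how they are chosen.

\subsection{The reading}

Fix a condition $e\in\bT$, to be called the \emph{prefix}. For $c\in\bT$, let
\[c[\eta]:=e(\kappa,\chi_\eta){}^\frown c(\kappa,\chi_\eta),\]
and let $H[\eta]:=\bigcup_{c\in H}c[\eta]$.

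Work in $W[H]$, and suppose that we have a $\bP_\eta$-generic filter
$g_\eta\in W[H\res\alpha_\eta]$ over $W$. For $i<\mu$, put
\[
B_\eta:=\Psi_\eta(\dot I_\eta^{g_\eta})\quad\text{and}\quad
A_{\eta,i}:=B_\eta\setminus\bigcup\{f_\eta(k)\mid k\le i,\ k\in S_\kappa\}.
\]
These sets are covers of $\dot I_\eta^{g_\eta}$. A list $h$ of length at most $\mu$
is processed as follows. Start with the empty chain $t^0$, and take unions at
limits. Let $t^{i+1}:=t$ if
\begin{itemize}
\item $h(i)=(0,\tau)$, where $\tau^G$ is a $\bP_\eta$-name whose value under $g_\eta$
is a condition $t\in\bQ_\eta$ extending $t^i$; and
\item either $h\res i$ has no entry of type $1$, or $\new(t,t^i)$ is included in
$A_{\eta,i}$ and is disjoint from every small $x$ such that $(1,x)$ occurs in
$h\res i$.
\end{itemize}
Otherwise, let $t^{i+1}:=t^i$. The final chain is the \emph{outcome} of $h$. Let
$O_\eta$ be the outcome of $H[\eta]$, and define
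\[
g_\xi:=\{p\in\bP_\xi\mid p(\eta)^{g_\eta}\sq O_\eta\text{ for all }\eta<\xi\}.
\]
We add the superscript $e$ to these objects when the prefix varies.

The \emph{state} of $c\in\bT$ at $\eta$ is the outcome of $c[\eta]$. It has a
$\bT_{\rho_\eta}$-name. We call $\eta$ \emph{active} in $c$ if $c[\eta]$ has an
entry of type $1$, and \emph{passive} otherwise. The set of active coordinates is
small. At a passive coordinate, the state depends only on $g_\eta$, so it is given
by a $\bP_\eta$-name.

\subsection{Faithful conditions}

Now let $\Gamma$ be any $\bP_\xi$-generic filter over $W$, and work in $W[\Gamma]$.
If $t$ is a proper initial segment of $T_\eta$ and $(N,y)$ is the next term, write
$N^+(t):=N[\Gamma_\eta]$. This is a suitable elementary submodel of
$V^W_{\chi_\eta}[\Gamma_\eta]$ that includes $N(t)$ and contains $t$ and $\hgt(t)$.
By (Q1), the points of $T_\eta$ after $t$ avoid all orthogonal sets in $N^+(t)$,
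and hence all small sets in $N^+(t)$.

\begin{defn}
A condition $c\in\bT$ is \emph{faithful at} $\eta<\xi$ if one of the following
holds.
\begin{enumerate}
\item $\eta$ is passive in $c$, and the value under $\Gamma_\eta$ of the
$\bP_\eta$-name for the state is an initial segment of $T_\eta$.
\item $\eta$ is active in $c$, and:
\begin{enumerate}
\item $c\res\rho_\eta$ decides the state to be a proper initial segment $t$ of
$T_\eta$;
\item $c\res\rho_\eta$ decides $\dot f_\eta(k)$ for all $k$ below the length of
$c[\eta]$;
\item $N^+(t)$ contains $e\res\rho_\eta$, $c\res\rho_\eta$, and all entries of
type $1$ in $c[\eta]$.
\end{enumerate}
\end{enumerate}
In Case~(2), $\hgt(t)$ is the \emph{height of $c$ at $\eta$}. Let
$\bS_\xi=\bS^e_\xi$ be the set of conditions that are faithful at every $\eta<\xi$.
\end{defn}

Note that $\bS^e_\eta\in W[\Gamma_\eta]$, and that membership in it depends only on
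$e\res\alpha_\eta$ and $c\res\alpha_\eta$. The next operation tries to raise all the
heights of a faithful condition to a given ordinal.

\begin{defn}
For $c\in\bS^e_\xi$ and $\delta<\kappa$, the \emph{sweep}
$v_\eta=\sw_\eta(e,c,\delta)$ is defined by recursion on $\eta\le\xi$. Let $v_0:=c$,
and take infima at limits. If $\eta$ is passive in $c$, or $c$ has height at least
$\delta$ at $\eta$, let $v_{\eta+1}:=v_\eta$. Otherwise, obtain $v_{\eta+1}$ by
replacing $v_\eta\res(\chi_\eta+1)$ with its $\lhd$-least extension in
$\bS^e_{\eta+1}\cap\bT_{\chi_\eta+1}$ that has height at least $\delta$ at $\eta$. If
there is no such extension, the sweep is undefined from $\eta+1$ on.
\end{defn}

A sweep makes fewer than $\mu$ changes, so the infima exist. The partial function
$\sw_\eta$ belongs to $W[\Gamma_\eta]$. It consults and changes only columns below
$\alpha_\eta$.

We shall prove the next two lemmas by simultaneous induction on $\xi<\lambda$, along
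with the construction.

\begin{lemma}\label{reading}
Let $e\in\bT$.
\begin{enumerate}
\item If $\Gamma$ is $\bP_\xi$-generic over $W$, $c\in\bS_\xi$ and $r\in\Gamma$, then
some extension of $c$ in $\bT$ forces $r\in\dot g_\xi$.
\item $\bT$ forces that $\dot g_\xi$ is $\bP_\xi$-generic over $W$.
\item If $\Gamma$ is $\bP_\xi$-generic over $W$, $c\in\bS_\xi$, and $E\in W$ is dense
open in $\bT$, then $c$ has an extension in $\bS_\xi\cap E$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{steer}
In $W$, $\bP_\xi$ is steerable.
\end{lemma}

Lemma~\ref{reading} at $\eta$ has two consequences that we use repeatedly. Let
$\gamma\ge\alpha_\eta$ and $c\in\bS_\eta\cap\bT_\gamma$.
\begin{enumerate}
\item[(T1)] If a statement about $\Gamma_\eta$ with parameters in $W$ holds in
$W[\Gamma_\eta]$, then some extension of $c$ in $\bS_\eta\cap\bT_\gamma$ forces the
same statement about $\dot g_\eta$ in $W[\dot g_\eta]$.
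\item[(T2)] If $\dot A$ is a $\bT_\gamma$-name for a cover of
$\dot I_\eta^{\dot g_\eta}$, and $a\in\dot I_\eta^{\Gamma_\eta}$, then for some small
$x$, an extension of $c$ in $\bS_\eta\cap\bT_\gamma$ forces $a\setminus x\s\dot A$.
\end{enumerate}
For (T1), let $r\in\Gamma_\eta$ force the statement. By Clause~(3), an extension of
$c$ in $\bS_\eta$ decides whether $r\in\dot g_\eta$. By Clause~(1), it decides
positively, and so does its restriction to $\gamma$. For (T2), note that $a\in W$.
Use (T1) to force $a\in\dot I_\eta^{\dot g_\eta}$, and then Clause~(3) to decide the
small set $a\setminus\dot A$.

\subsection{Choosing the iterands}\label{choose}

In $W[H]$, for $p\in\bP_\xi$ and $e\in\bT$, define $p^e\in j(\bP_\xi)$, with support
included in $j``\xi$, as follows. The name $p^e(j(\eta))$ denotes the sequence
$j\circ O^e_\eta$ if this is a condition extending $j(p(\eta))$, and denotes
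$j(p(\eta))$ otherwise. Thus $p^e\res j(\eta)=(p\res\eta)^e$. For fixed $\xi<\lambda$
there are at most $\mu$ conditions of this form, since only a bounded part of $e$
matters.

Suppose that the construction has been carried out below $\eta$, and that
Lemmas \ref{reading} and \ref{steer} hold for all $\xi\le\eta$. Along the way we
choose $\bT$-names for a tower in $M^*$, of submodels of $H^{M^*}_{j(\lambda)}$. Stage
$\eta$ adds two terms, $(j(\eta),L_\eta,K_\eta)$ and then
$(j(\eta),L'_\eta,K'_\eta)$.

\smallskip\noindent\textbf{Step 1.}
If $l(\eta)$ is a pair consisting of an ordinal and a $\bP_\eta$-name for a nontrivial
$P_\mu$-ideal on it, let $(X_\eta,\dot I_\eta):=l(\eta)$. Otherwise use $\kappa$ and
$[\kappa]^{\le\mu}$. Choose any $\dot b_\eta$ as in Definition~\ref{defiter}.

\smallskip\noindent\textbf{Step 2.}
In $M^*$, let $\dot B^*_\eta$ be a $j(\bP_\eta)$-name for
\[
\{y\in X_\eta\mid j(y)\in j(\dot b_\eta)(J)\},\quad\text{where }
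J=j(\dot I_\eta)\cap j``([X_\eta]^{\le\mu})^W.
\]
Choose names for the next term of the tower, such that $L_\eta$ contains
$\dot B^*_\eta$ and every $p^e$ with $p\in\bP_\eta$ and $e\in\bT$. By the
$\lambda$-cc, there is $\beta<\lambda$ such that it is forced that every subset of
$X_\eta$ in $K_\eta$ has the form $\tau^{G\times H}$ with $\tau\in V_\beta$. Take
$\beta$ above $\kappa$, $(2^{|X_\eta|})^W$ and all earlier $\chi_\zeta$, and let
$\alpha_\eta:=\beta+1$. In $W[H\res\alpha_\eta]$, the set $V_\beta$ of the ground
model has size $\mu$. So, by Lemma~\ref{interp}, we can choose the name for
$\Psi_\eta$ such that it is forced that
\begin{equation}\label{domB}
\Psi_\eta(J)\s^*B\quad\text{whenever }B\in K_\eta\cap\mathcal P(X_\eta)
\text{ is a cover of }J.
\end{equation}

\smallskip\noindent\textbf{Step 3.}
In $W$, let $R_\eta:=\kappa\cup[X_\eta]^{\le\mu}\cup\bT_{\alpha_\eta}$. If $c\in\bT$
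and the list $c(\mu,\kappa)$ has length at most $i$, let $\pad_i(c)$ be obtained by
extending this list to length $i+1$ with entries $(0,\emptyset)$. Then $\pad_i(c)$
forces $i\notin S_\kappa$.

We define $\varphi_\eta(P,i)$ in $W[\Gamma_\eta]$. It is empty unless
$\delta:=P\cap\kappa$ is an ordinal $\ge\mu$ and $i\in S_\delta$. For each such $P$,
fix a bijection $\pi_P:\mu\to P$. Consider all pairs $(m,e)$, with $m<i$ and
$e\in\pi_P``i\cap\bT_{\alpha_\eta}$, such that:
\begin{itemize}
\item $\{\pi_P(n)\mid(m,n)\in D^\delta_i\}$ is a linearly ordered subset of
$\bT_{\alpha_\eta}$, with infimum $c$;
\item $v:=\sw_\eta(e,\pad_i(c),\delta)$ is defined and belongs to $\bS^e_\eta$.
\end{itemize}
For each such pair, use (T2) to choose a small $x\s X_\eta$ such that some extension
of $v$ in $\bS^e_\eta\cap\bT_{\alpha_\eta}$ forces that the set
$b_\eta(P\cap I_\eta)\setminus x$ of $W$ is included in $\dot B^e_\eta$. Let
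$\varphi_\eta(P,i)$ be the union of these fewer than $\mu$ small sets.

\smallskip\noindent\textbf{Step 4.}
In $M^*$, let $\dot f^*_\eta$ be a $j(\bP_\eta)$-name for the function
\[i\mapsto\{y\in X_\eta\mid j(y)\in j(\dot\varphi_\eta)(j``R_\eta,i)\}.\]
Choose names for the next term of the tower, with $\dot f^*_\eta\in L'_\eta$. As in
Step~2, there is $\rho_\eta\in(\alpha_\eta,\lambda)$ for which it is forced that all
functions from $\mu$ to $[X_\eta]^{<\mu}$ in $K'_\eta$ occur in a sequence
$\langle f^k\mid k<\mu\rangle$ of such functions that has a $\bT_{\rho_\eta}$-name. Let
$f_\eta(i):=\bigcup_{k<i}f^k(i)$. Then, for every $f:\mu\to[X_\eta]^{<\mu}$ in $K'_\eta$,
\begin{equation}\label{domf}
f(i)\s f_\eta(i)\quad\text{for all sufficiently large }i<\mu.
\end{equation}

\smallskip\noindent\textbf{Step 5.}
Let $z_\eta$ list the objects required by Definition~\ref{defiter}, together with:
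\begin{itemize}
\item $\kappa$, $\alpha_\eta$, $\bT_{\rho_\eta}$ and $\dot f_\eta$;
\item the map $e\mapsto(\dot g^e_\eta,\dot B^e_\eta)$ on $\bT_{\rho_\eta}$;
\item $\bP_\eta$-names for the relation $c\in\bS^e_\eta$ and for the function
$\sw_\eta(e,c,\delta)$, both restricted to $e,c\in\bT_{\rho_\eta}$.
\end{itemize}
Let $\chi_\eta<\lambda$ be an inaccessible with $z_\eta\in V^W_{\chi_\eta}$. This
determines $\dot\bQ_\eta$.

\smallskip
The order of the steps matters. The function $\varphi_\eta$ takes account of the
restriction imposed by $B_\eta$. It cannot also take account of $f_\eta$, which is
chosen later. We shall get around this by padding, since $f_\eta(i)$ is ignored by the
reading when $i\notin S_\kappa$.

\subsection{Genericity}

\begin{proof}[Proof of Lemma~\ref{reading}]
Assume both lemmas below $\xi$. Fix $e$ and a generic $\Gamma\s\bP_\xi$, and work in
$W[\Gamma]$. This model has the same small sequences of elements of $W$ as $W$ does,
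and the same small sequences of elements of $V$ as $V$ does. All coordinates mentioned
are below $\xi$.

\begin{claim}\label{closed}
Let $\eta\le\xi$.
\begin{enumerate}
\item $\bS_\eta$ is closed under infima of small descending sequences.
\item If $c\in\bS_\xi$ and $\sw_\eta(e,c,\delta)$ is defined, then it belongs to
$\bS_\eta$.
\end{enumerate}
\end{claim}
\begin{cproof}
(1) At each coordinate, the state of the infimum is the union $t$ of the states. A
coordinate active in the infimum is active in a tail of the sequence. In that case
$N^+(t)$ includes the earlier models and is closed under small sequences, so it
contains the required objects.

(2) Use induction on $\eta$, with Clause~(1) at limits. The only successor case to
check is that $\eta$ is active in $c$, with a state $t$ of height at least $\delta$.
Then $N^+(t)$ contains $e\res\rho_\eta$, $c\res\rho_\eta$ and $\delta$. By Step~5, it
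contains $\sw_\eta(e,c,\delta)\res\rho_\eta$. The list at $\eta$ has not changed, so
the sweep is faithful at $\eta$.
\end{cproof}

\begin{claim}\label{absorb}
Suppose that $c\in\bS_{\eta+1}$, that $\eta$ is active in $c$ with state $t$, and that
$c[\eta]$ has length $i$. Let $v\le c$ be in $\bS_\eta$ with $v[\eta]=c[\eta]$. Let $t'$
be a proper initial segment of $T_\eta$ extending $t$, such that:
\begin{itemize}
\item $v\res\rho_\eta\in N^+(t')$;
\item some extension of $v\res\rho_\eta$ in $\bS_\eta\cap\bT_{\rho_\eta}$ forces
$\new(t',t)\s\dot A_{\eta,i}$.
\end{itemize}
Then $v\res(\chi_\eta+1)$ has an extension in $\bS_{\eta+1}\cap\bT_{\chi_\eta+1}$ whose
state at $\eta$ is $t'$.
\end{claim}
\begin{cproof}
Let $E$ be the set of $w\in\bT_{\rho_\eta}$ that force $\new(t',t)\s\dot A_{\eta,i}$,
decide $\dot f_\eta(i)$, and force that $t'$ satisfies (Q1) and (Q2) in
$W[\dot g_\eta]$. As a function of $e\res\rho_\eta$, this set is definable in
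$V^W_{\chi_\eta}$ from $z_\eta,t,t',i$. So $E\in N^+(t')$. By the hypothesis, (T1), and
Lemma~\ref{reading}(3) at $\eta$, there is $w\le v\res\rho_\eta$ in $E\cap\bS_\eta$. By
elementarity we may take $w\in N^+(t')$.

In $v\res(\chi_\eta+1)$, replace the part below $\rho_\eta$ by $w$. Then append
$(0,\tau)$ to the list at $(\kappa,\chi_\eta)$, where $\tau\in V_{\chi_\eta}$ and
$\tau^G$ is the check name for $t'$. The small sets occurring in entries of type $1$
of $c[\eta]$ belong to $N^+(t)$, so they miss $\new(t',t)$. Thus the new state is $t'$,
and the resulting condition is faithful at $\eta$.
\end{cproof}

Call $c\in\bS_\xi$ \emph{$\delta$-advanced} if it has height at least $\delta$ at all of
its active coordinates.

\begin{claim}\label{advance}
For all $\delta<\kappa$, every $c\in\bS_\xi$ has a $\delta$-advanced extension in
$\bS_\xi$.
\end{claim}
\begin{cproof}
We use induction on $\delta$. It suffices to reach height $\delta$ at the coordinates
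active in $c$, since we can then repeat $\omega$ times and take the infimum. The case
$\delta=0$ is trivial, and limits of cofinality less than $\mu$ are handled by
Claim~\ref{closed}(1).

$\blacktriangleright$ To pass from $\delta$ to $\delta+1$, assume that $c$ is
$\delta$-advanced. By Claim~\ref{closed}(2), it suffices to show that
$\sw_\xi(e,c,\delta+1)$ is defined. So suppose that $v:=\sw_\eta(e,c,\delta+1)$ is
defined, and that $\eta$ is active in $c$ with a state $t$ of height $\delta$. Let $i$ be
the length of $c[\eta]$. As $\delta\in N^+(t)$, we have $v\res\rho_\eta\in N^+(t)$. Hence
$N^+(t)$ contains the set $Z$ of all $y\in X_\eta$ such that no extension of
$v\res\rho_\eta$ in $\bS_\eta\cap\bT_{\rho_\eta}$ forces $y\in\dot A_{\eta,i}$. By (T2),
$Z$ is orthogonal to $I_\eta$, so the next point of $T_\eta$ is not in $Z$. Apply
Claim~\ref{absorb} to the immediate successor of $t$ along $T_\eta$, whose height is
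greater than $\delta$.

$\blacktriangleright$ Suppose that $\cf(\delta)=\mu$, and let
$\langle\delta_k\mid k<\mu\rangle$ increase to $\delta$. Build a continuous descending
sequence $\langle c_k\mid k<\mu\rangle$ in $\bS_\xi$ such that $c_0=c$ and $c_{k+1}$ is
$\delta_k$-advanced. Call $\eta$ \emph{stuck} if it is active in some $c_k$, but no $c_k$
has height at least $\delta$ at $\eta$. If no coordinate is stuck, then $c_i$ is
$\delta$-advanced for club many $i$. Otherwise, list the stuck coordinates as
$\langle\eta_m\mid m<\mu\rangle$, possibly with repetitions.

For stuck $\eta$, let $t_\eta$ be the union of the states at $\eta$ of those $c_k$ in
which $\eta$ is active. This is a proper initial segment of $T_\eta$, of height $\delta$,
whose length has cofinality $\mu$. Put $P_\eta:=N(t_\eta)\cap R_\eta$, so that
$P_\eta\cap\kappa=\delta$, and let $\pi_\eta:=\pi_{P_\eta}$ be the bijection from Step~3
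at stage $\eta$. By faithfulness, $P_\eta$ contains $e\res\alpha_\eta$ and includes
\[C_\eta:=\{c_k\res\alpha_\eta\mid\eta\text{ is active in }c_k\}.\]
Let $A:=\{(m,n)\in\mu\times\mu\mid\pi_{\eta_m}(n)\in C_{\eta_m}\}$.

For each stuck $\eta$, the following hold for club many $i<\mu$:
\begin{enumerate}
\item[(a)] $\eta$ is active in $c_i$, and $c_i[\eta]$ has length $i$;
\item[(b)] $e\res\alpha_\eta\in\pi_\eta``i$, and $c_i\res\alpha_\eta$ is the infimum of
$C_\eta\cap\pi_\eta``i$;
\item[(c)] if $t$ is the state of $c_i$ at $\eta$, then
$\new(t_\eta,t)\s b_\eta(P_\eta\cap I_\eta)\setminus\varphi_\eta(P_\eta,i)$.
\end{enumerate}
For (a), the lists grow unboundedly because the states do. For (c), the lengths of the
states agree on a club with a sequence witnessing (Q2) for $t_\eta$.

By Lemma~\ref{collapse}(2), we can therefore fix $i<\mu$ such that:
\begin{itemize}
\item $D^\delta_i=A\cap(i\times i)\ne\emptyset$;
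\item (a)--(c) hold for $\eta_m$ whenever $m<i$;
\item if $\eta$ is active in $c_i$, then either $c_i$ has height at least $\delta$ at
$\eta$, or $\eta=\eta_m$ for some $m<i$;
\item $c_i(\mu,\kappa)$ has length at most $i$.
\end{itemize}
Let $c^+:=\pad_i(c_i)$. Since $c^+\res\rho_\eta$ is definable from $c_i\res\rho_\eta$,
$\mu$, $\kappa$ and $i$, we have $c^+\in\bS_\xi$. It remains to show that
$\sw_\xi(e,c^+,\delta)$ is defined.

Suppose that $\eta=\eta_m$ with $m<i$, and that $v:=\sw_\eta(e,c^+,\delta)$ is defined.
Let $t$ be the state of $c^+$ at $\eta$. By (b) and Claim~\ref{closed}(2), the pair
$(m,e\res\alpha_\eta)$ was considered in the definition of $\varphi_\eta(P_\eta,i)$, and
the sweep associated with it was $v\res\alpha_\eta$. So, by (c), some
$w\le v\res\alpha_\eta$ in $\bS_\eta\cap\bT_{\alpha_\eta}$ forces
$\new(t_\eta,t)\s\dot B_\eta$.

For $k<i$, the condition $c_i\res\rho_\eta$ decides $\dot f_\eta(k)$. The decided value is
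a small set in $N^+(t)$, so it misses $\new(t_\eta,t)$. Also, $c^+$ forces
$i\notin S_\kappa$. Thus the infimum of $w$ and $v\res\rho_\eta$, which belongs to
$\bS_\eta$, forces $\new(t_\eta,t)\s\dot A_{\eta,i}$. Finally, $N^+(t_\eta)$ contains
$e\res\rho_\eta$, $c^+\res\rho_\eta$ and $\delta$, and hence $v\res\rho_\eta$. By (a) and
Claim~\ref{absorb}, the sweep is defined at $\eta+1$.
\end{cproof}

We now prove Clause~(1). Given $c\in\bS_\xi$ and $r\in\Gamma$, build descending sequences
$\langle c_n\mid n<\omega\rangle$ in $\bS_\xi$ and $\langle r_n\mid n<\omega\rangle$ in
$\Gamma$, starting with $c$ and $r$. The names for the passive states of $c_n$ form a
condition in $\bP_\xi$, because row $\kappa$ of $e$ and of $c_n$ has at most $\mu$ lists in
$W$. This condition is in $\Gamma$, by Lemma~\ref{basic}(1). Using Lemma~\ref{basic}(2),
choose $r_{n+1}$ below it such that $r_{n+1}\res\eta$ decides $r_{n+1}(\eta)$ for every
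$\eta$ active in $c_n$. Using Claim~\ref{advance}, choose $c_{n+1}$ whose states at these
coordinates extend the decided values.

Let $c_\omega$ and $r_\omega$ be the infima. If $\eta$ is active in $c_\omega$, then
$r_\omega\res\eta$ forces that $r_\omega(\eta)$ is an initial segment of the state. If
$\eta$ is passive, then it forces that $r_\omega(\eta)$ extends the state.

By the $\kappa$-cc of $\bC_\kappa$, the columns $\chi_\eta$, for $\eta$ in the support of
$r_\omega$, lie in a set $Y\in V$ of fewer than $\kappa$ inaccessibles from
$(\kappa,\lambda)$. There is a sequence $\langle\tau_\chi\mid\chi\in Y\rangle\in V$, with
$\tau_\chi\in V_\chi$, such that $\tau_{\chi_\eta}^G=r_\omega(\eta)$ whenever
$\chi_\eta\in Y$. Append $(0,\tau_\chi)$ to $c_\omega(\kappa,\chi)$ for every $\chi\in Y$
that is not the column of an active coordinate. The result is a condition in $\bT$. By
induction on $\eta\le\xi$, it forces $r_\omega\res\eta\in\dot g_\eta$ and
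$r\res\eta\in\dot g_\eta$. This proves Clause~(1).

Return to $W$.

\begin{claim}\label{dense}
For every $c\in\bT$ there are $c'\le c$ and $q\in\bP_\xi$ such that
$q\Vdash c'\in\dot\bS_\xi$.
\end{claim}
\begin{cproof}
Build a descending $\omega$-sequence from $c$ in which each term decides the following
for every $\eta$ active in the preceding term $d$: the state of $d$ at $\eta$, and
$\dot f_\eta(k)$ for all $k$ below the length of $d[\eta]$. The infimum $c'$ decides the
corresponding objects for itself, and $c'\res\rho_\eta$ suffices to decide those at $\eta$.

Define $q(\eta)$ by recursion, maintaining that $q\res\eta\Vdash c'\in\dot\bS_\eta$. For
passive $\eta$, let $q(\eta)$ be the name for the state. Suppose that $\eta$ is active with
state $t$. Since $c'$ forces $t\in\dot\bQ_\eta^{\dot g_\eta}$, Clause~(1) at $\eta$ implies
that $q\res\eta\Vdash t\in\dot\bQ_\eta$. Let $q(\eta)$ name an immediate successor of $t$
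whose last model contains $e\res\rho_\eta$, $c'\res\rho_\eta$ and $c'[\eta]$.
\end{cproof}

For Clause~(2), let $D\s\bP_\xi$ be dense and let $c\in\bT$. Take $c'$ and $q$ from
Claim~\ref{dense}. Applying Clause~(1) to a generic filter containing $q$, we get an
extension of $c$ forcing that $\dot g_\xi$ meets $D$. So $g_\xi$ meets all dense sets. It is
upward closed, since the filters $g_\eta$, $\eta<\xi$, are generic. Given $p,p'\in g_\xi$,
Lemma~\ref{basic}(1) shows that some $r\in g_\xi$ either extends both, or is such that some
$r\res\eta$ forces $r(\eta)$ to be incomparable with $p(\eta)$ or with $p'(\eta)$. The latter
is impossible, as the three values are initial segments of $O_\eta$. Hence $g_\xi$ is a
generic filter.

For Clause~(3), suppose that $r\Vdash c\in\dot\bS_\xi$. By Clause~(1), some $c_1\le c$ in $E$
forces $r\in\dot g_\xi$. Apply Claim~\ref{dense} to $c_1$, obtaining $c'$ and $q$. By
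Clause~(1) again, some extension of $c'$ forces $q\in\dot g_\xi$. So $q$ and $r$ are
compatible, and Clause~(3) follows by density.
\end{proof}

\section{The model}\label{model}

\begin{proof}[Proof of Lemma~\ref{steer}]
Assume Lemma~\ref{steer} below $\xi$ and Lemma~\ref{reading} up to and including $\xi$. In
$W$, let $\mathcal A\in[\bP_\xi]^{\le\mu}$ and let $\mathcal D$ be a family of at most $\mu$
dense open sets. By elementarity, it suffices to find in $M^*$ a scheme on
$j(\mathcal A)=j``\mathcal A$ with values in $j(D)$ for all $D\in\mathcal D$.

Fix a set $Y\in V$ of fewer than $\kappa$ inaccessibles from $(\kappa,\lambda)$ that contains
$\chi_\eta$ whenever $\eta$ is in the support of a member of $\mathcal A$. Given
$p\in\mathcal A$ and a menu $F$ for $j(\bP_\xi)$, choose a prefix $e$, using only row $\kappa$,
as follows.
\begin{itemize}
\item For each $\chi\in Y$, start the list at $(\kappa,\chi)$ with an entry $(0,\tau_\chi)$.
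Arrange that $\tau_\chi^G=p(\eta)$ if $\chi=\chi_\eta$ with $\eta<\xi$.
\item Whenever $j(\eta)\in\dom(F)$, append $(1,j^{-1}[F(j(\eta))])$ to the list at
$(\kappa,\chi_\eta)$.
\end{itemize}
Then $p\in g^e_\xi$. The chain $O^e_\eta$ depends only on $p\res(\eta+1)$ and
$F\res(j(\eta)+1)$, and not on the choice of the names $\tau_\chi$. Put $p^F:=p^e$. It depends
on $F$ only through the sets $j^{-1}[F(j(\eta))]$, and there are at most $\mu$ possibilities
for this information. So the map $(j(p),F)\mapsto p^F$ belongs to $M^*$ and satisfies (S1)
and (S2).

The terms chosen at stages $\eta<\xi$ form a tower in $M^*$, and $p^F\res j(\eta)\in L_\eta$
for every $\eta<\xi$. Let $\sigma$ be the scheme that Lemma~\ref{tower} provides in $M^*$, and
define
\[\sigma^*(j(p),F):=\sigma(p^F,F).\]
Then $\sigma^*(j(p),F)\le j(p)$, and $\sigma^*$ satisfies (S1) and (S2). Fix $p$, $F$ and $e$
as above, and let $q:=\sigma^*(j(p),F)$.

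We claim that, for all $\eta\le\xi$, $q\res j(\eta)$ is a lower bound for $j``g_\eta$. The
support of $j(r)$ is the pointwise image of the support of $r$, so the induction is immediate
at limits. Suppose that the claim holds at $\eta<\xi$. Let $\Gamma^*$ be $j(\bP_\eta)$-generic
over $W[H]$ with $q\res j(\eta)\in\Gamma^*$, and lift the embedding to
$j:W[g_\eta]\to M^*[\Gamma^*]$. Write $I:=\dot I_\eta^{g_\eta}$. By the definition of $p^e$, it
suffices to show that $t^*:=j\circ O_\eta$ belongs to $j(\bQ_\eta)$.

Every proper initial segment of $t^*$ is the image of a condition. As $g_{\eta+1}$ is generic,
the models of $O_\eta$ exhaust $V^W_{\chi_\eta}$. Therefore the length of $t^*$ has cofinality
$\mu$, and
\[N(t^*)\cap j(I)=j``I,\qquad N(t^*)\cap j(R_\eta)=j``R_\eta.\]
So we only have to check (Q2) at the top. Let $B^*$ and $f^*$ be the values of
$\dot B^*_\eta$ and $\dot f^*_\eta$. Since $j(\bP_\eta)$ adds no $\mu$-sequences, the conditions
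deciding these names form dense open sets, in $L_\eta$ and $L'_\eta$ respectively. By the choice
of $\sigma$, it follows that $B^*\in K_\eta$ and $f^*\in K'_\eta$.

The set $B^*$ is a cover of $I$, because $j(a)=j``a$ for $a\in I$. By \eqref{domB},
$B_\eta\s^*B^*$. By \eqref{domf}, $f^*(i)\s f_\eta(i)$ for all large $i$. Moreover,
$j``R_\eta\cap\lambda=\kappa$, so Step~3 and elementarity give $f^*(i)=\emptyset$ for
$i\notin S_\kappa$.

Let $\langle t^i\mid i<\mu\rangle$ be the continuous sequence of chains produced in processing
$H[\eta]$. This list has an entry of type $1$. For all $i$ beyond the first such entry,
$\new(O_\eta,t^i)\s A_{\eta,i}$. The small set $B_\eta\setminus B^*$ misses $\new(O_\eta,t^i)$
for all large $i$. Hence
\[\new(O_\eta,t^i)\s B^*\setminus f^*(i)\quad\text{for all sufficiently large }i<\mu.\]
Thus the lengths of the $t^i$ witness (Q2) for $t^*$, and the claim is proved. Since $g_\xi$
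meets every $D\in\mathcal D$, we get $q\in j(D)$.

It remains to verify (S3). At coordinates outside $j``\xi$, the names given by $\sigma$ work.
At $j(\eta)\in\dom(F)$, the choice of $e$ ensures that the points of $t^*$ after $j(p(\eta))$
lie in $j``B_\eta\setminus F(j(\eta))$. We have $j``B_\eta\in j(I)$, as $B_\eta\s^*B^*$. Also,
\[B_\eta=\Psi_\eta(\{a\in([X_\eta]^{\le\mu})^W\mid j(a)\in j(\dot I_\eta)^{\Gamma^*}\}).\]
As $\Psi_\eta\in M^*$, this gives a $j(\bP_\eta)$-name for $j``B_\eta$ that is independent of $p$
and $F$. We let this name denote $\emptyset$ whenever the recipe does not produce a member of
$j(\dot I_\eta)$. Its union with the name given by $\sigma$ is as required.
\end{proof}

This completes the construction of the iteration. Let $\bP_\lambda$ be its direct limit.

\begin{proof}[Proof of Theorem~A]
The forcing is $\bC_\kappa*\dot\bP_\lambda$, which is $({<}\mu)$-closed. Let $\Gamma$ be
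$\bP_\lambda$-generic over $W$. Each $\bP_\xi$, $\xi<\lambda$, belongs to $V^W_\lambda$, so
$\bP_\lambda$ has size $\lambda$ and is $\lambda$-cc, by the $\Delta$-system lemma. Hence every
$\mu$-sequence of ordinals in $W[\Gamma]$ lies in some $W[\Gamma_\xi]$, and so in $W$, by
Lemma~\ref{steer}. Therefore $\mu^{<\mu}=\mu$ and $\kappa=\mu^+=2^\mu$ in $W[\Gamma]$.

Since the models of $T_\eta$ exhaust $V^W_{\chi_\eta}$, the branch $T_\eta$ has length $\kappa$
and collapses $\chi_\eta$ to $\kappa$. So $\lambda=\kappa^+=2^\kappa$. The assertion about $\gch$
follows from closure below $\mu$, and by counting names from $\lambda$ on. Note also that the
points of $T_\eta$ form a set of size $\kappa$ all of whose subsets of size $\mu$ belong to
$I_\eta$.

To verify $\pid_\mu$, let $I$ be a nontrivial $P_\mu$-ideal on an ordinal $X$ in $W[\Gamma]$. Fix a
name $\dot I$ for it which is forced by every condition to be such an ideal. In $W$, choose an
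embedding $k:W\to W'$ with critical point $\lambda$ such that $k(l)(\lambda)=(X,\dot I)$ and $W'$ is
closed under sequences of length $2^{2^{|X|+\lambda}}$. Then $W'$ agrees that $\dot I$ names a
nontrivial $P_\mu$-ideal. So $k(\bP_\lambda)$ is the limit of an ideal iteration that begins with
$\bP_\lambda$ and uses $\dot I$ at stage $\lambda$. The embedding $k$ fixes $\bP_\lambda$ pointwise.
Extend $\Gamma$ to a $k(\bP_\lambda)$-generic filter $\Gamma'$ over $W'$, and lift to
$k:W[\Gamma]\to W'[\Gamma']$.

By elementarity and the previous paragraph, in $W'[\Gamma']$ there is $Y\in[X]^\kappa$ with
$[Y]^\mu\s I$. As $k\res X\in W'$, the set $k``Y$ is in $W'[\Gamma']$. Each of its subsets of size
$\mu$ in that model has the form $k``a=k(a)$ for some $a\in I$, and so belongs to $k(I)$. Thus $k(I)$
satisfies the first alternative of $\pid_\mu$ in $W'[\Gamma']$. By elementarity, so does $I$ in
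$W[\Gamma]$.
\end{proof}

\section{Subadditive colorings and Souslin trees}\label{apps}

The following arguments are the familiar ones for $\mu=\omega$; see \cite[\S3.4]{kf3} and
\cite{viale} for the first, and \cite{at} for the second.

\begin{prop}\label{conseq}
Suppose that $\pid_\mu$ holds.
\begin{enumerate}
\item If $\nu>\mu^+$ is regular, then no subadditive $c:[\nu]^2\to\mu$ is unbounded.
\item There are no $\mu^+$-Souslin trees.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $D_{\le i}(\beta):=\{\alpha<\beta\mid c(\alpha,\beta)\le i\}$. Let $I$ consist of the sets
$a\in[\nu]^{\le\mu}$ that have small intersection with every $D_{\le i}(\beta)$. By subadditivity,
$D_{\le i}(\gamma)\cap\beta=D_{\le i}(\beta)$ whenever $\beta<\gamma$ and $c(\beta,\gamma)\le i<\mu$. So
membership of $a$ in $I$ can be tested at any single $\beta$ with $a\s\beta$. It follows from
Lemma~\ref{interp} that $I$ is a $P_\mu$-ideal.

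A subset of $\nu$ of size $\mu^+$ is bounded, so it meets some $D_{\le i}(\beta)$ in $\mu^+$ points. Thus
the first alternative fails, and there is an orthogonal $Z\in[\nu]^\nu$. For $\beta\in Z$, the function
$c(\cdot,\beta)$ is bounded on $Z\cap\beta$. Otherwise it would be injective on a subset of $Z\cap\beta$
of size $\mu$, and this subset would belong to $I$. The same bound works for $\nu$ many $\beta\in Z$, so
$c$ is not unbounded.

(2) Suppose that $T$ is a $\mu^+$-Souslin tree. Let $I$ consist of the sets $a\in[T]^{\le\mu}$ such that
every node has fewer than $\mu$ predecessors in $a$. For a subset of the first $\delta$ levels, it is
enough to test the nodes of height at most $\delta$. So $I$ is a $P_\mu$-ideal, by Lemma~\ref{interp}.

If $Y\in[T]^{\mu^+}$ and $[Y]^\mu\s I$, then $Y$ is a tree of height at most $\mu$, and one of its levels
is an antichain of size $\mu^+$. If $Z\in[T]^{\mu^+}$ is orthogonal to $I$, then all antichains of $Z$ are
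small. So $Z$ is a tree of height $\mu^+$ with small levels, and it has a cofinal branch by Kurepa's lemma
(see \cite[\S7]{kan}). Both alternatives are impossible.
\end{proof}

\begin{proof}[Proof of Theorem~B]
It is well known that $\gch$ can be forced while preserving a huge cardinal. So suppose that $\gch$ holds
and that $\lambda$ is huge with target $\lambda'$. By standard reflection arguments \cite[\S24]{kan},
$V_{\lambda'}$ satisfies that $\lambda$ is supercompact and that some $\kappa<\lambda$ is almost huge with
target $\lambda$. Apply Theorem~A in $V_{\lambda'}$ with $\mu=\omega_1$. The two consequences are given by
Proposition~\ref{conseq}.
\end{proof}

We do not know whether the large cardinal hypothesis can be reduced. Our method also treats only one
cardinal at a time, which leaves the following open.

\begin{q}
Is $\gch$ consistent with $\pid_\mu$ holding for all regular $\mu$ simultaneously?
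\end{q}

\end{document}
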